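\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\new}{\mathrm{new}}

\title{Spectral gap of random flat bundles and double covers\\ on hyperbolic surfaces of large genus}
\author{Claude}
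\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound from below the spectrum of the Laplacian twisted by a random flat bundle on a closed hyperbolic surface of large genus $g$. The structure group may be finite or a compact Lie group, and it may stay fixed. We show that there is no eigenvalue below $\frac14-o(1)$ when the surface has few loops of length $R$ through each point, for some $R\gg(\log\log g)^2$. If the group is not perfect, we also need a mild lower bound on the Cheeger constant. In particular, random double covers have an asymptotically optimal relative spectral gap, as Mohanty, O'Donnell and Paredes proved for graphs. We deduce that there are closed surfaces with logarithmic systole and $\lambda_1\to\frac14$, and infinite towers of double covers with $\lambda_1\ge\frac14-\varepsilon$. The proof uses, in the regime of large genus, an absolute continuity argument that Dahlqvist and Lemoine developed for the Yang--Mills measure in large rank.
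\end{abstract}

\section{Introduction}

This article concerns the bottom of the spectrum of the Laplacian on a closed hyperbolic surface, twisted by a random flat bundle. The bundle is sampled from the Yang--Mills measure of zero area. For a finite structure group this amounts to choosing a cover of the surface uniformly at random, the simplest case being a double cover. We let the genus tend to infinity and allow the group to stay fixed.

We first recall where the problem comes from and what is known. The reference value is $\frac14$, the bottom of the spectrum of the hyperbolic plane. By a theorem of Huber \cite{Hub}, the first non-zero eigenvalue $\lambda_1$ of a closed surface is at most $\frac14+o(1)$ in large genus. Hide and Magee \cite{HM} proved Buser's conjecture that this value can be approached. It is now known to be typical, both for the Weil--Petersson measure \cite{AM} and, as far as new eigenvalues are concerned, for random covers of large degree of a fixed surface \cite{MPvH}.\footnote{See \cite{MN,Pet} for recent surveys.} In the results on covers and flat bundles \cite{MNP,HM,LM,Zar,MPvH,HMT}, the base is fixed and the rank tends to infinity. They give no information on covers of bounded degree.

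For regular graphs, the opposite regime is well understood. Bilu and Linial \cite{BL} proposed to build optimal expanders by taking repeated double covers, and Marcus, Spielman and Srivastava \cite{MSS} carried this out for bipartite graphs. Mohanty, O'Donnell and Paredes \cite{MOP} then showed that a \emph{random} double cover is nearly optimal, provided that the base has $n$ vertices and at most one cycle in each ball of radius $r\gg(\log\log n)^2$. This was extended to abelian covers in \cite{JMOPT}. To our knowledge, no counterpart of these results was known for closed surfaces. The proofs for graphs use the independence of the variables carried by the edges, and a flat bundle on a closed surface has no such independence.

Our main result, Theorem \ref{thm:main}, is the counterpart of the theorem of \cite{MOP} for surfaces. It holds for all finite groups and for compact Lie groups, with a constant independent of the group. It applies in particular to Weil--Petersson random surfaces (Theorem \ref{thm:WP}). Our second result, Theorem \ref{thm:tower}, provides surfaces with an asymptotically optimal spectral gap and logarithmic systole, as well as infinite towers of double covers with a nearly optimal gap.

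To replace independence we use the key idea of Dahlqvist and Lemoine \cite{DL}. The holonomy in a subsurface is absolutely continuous with respect to a free model. Its density is a ratio of partition functions, which the Witten zeta function controls. In \cite{DL} the surface is fixed, and the density stays bounded as the rank grows. Here the complement of the subsurface has large genus, and the density is exponentially close to $1$. This makes most terms of the trace formula negligible. We count the others by a geometric argument, which borrows from \cite{MOP,AHL} and from the study of filling geodesics in \cite{WX,AM}.

Section \ref{sec:setup} gives the definitions, the results and an outline of the proof. Section \ref{sec:PF} establishes the absolute continuity relation. Section \ref{sec:count} counts the geodesics to which it does not apply. The theorems are proved in Section \ref{sec:proofs}.

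\tableofcontents

\section{Setup and statement of results}\label{sec:setup}

\subsection{Hyperbolic surfaces and twisted Laplacians}

Throughout, $X=\Gamma\backslash\Hyp$ is a closed, connected, oriented hyperbolic surface of genus $g$. We write $\sys(X)$ for the length of its shortest closed geodesic. Its Cheeger constant $h(X)$ is the infimum of $|\partial U|/\area(U)$ over domains $U$ with at most half of the total area, where $|\cdot|$ denotes length. We measure the local complexity of $X$ at scale $R$ by
\[
M(X,R)=\max_{z\in\Hyp}\#\{\gamma\in\Gamma: d(z,\gamma z)\le R\}.
\]
This number equals $1$ when $R<\sys(X)$. We call $X$ \emph{$R$-untangled} if, for every $z$, the elements counted above generate a cyclic group. In that case
\begin{equation}\label{eq:untangled}
M(X,R)\le 1+2R/\sys(X).
\end{equation}

For a unitary representation $\sigma:\Gamma\to\U(d)$, let $\lambda_0(X,\sigma)$ be the smallest eigenvalue of the Laplacian on $\sigma$-equivariant functions $\Hyp\to\mathbb{C}^d$. A flat bundle is trivial over an embedded disc. Hence, if $X$ contains an embedded disc of radius $r$, then
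\begin{equation}\label{eq:upper}
\lambda_0(X,\sigma)\le \tfrac14+o(1)\quad\text{as } r\to\infty,\text{ uniformly in }X\text{ and }\sigma.
\end{equation}

The spectrum of a finite cover $Y\to X$ consists of that of $X$ and of \emph{new} eigenvalues, the smallest of which we denote by $\lambda_{\new}(Y/X)$. If $Y$ is defined by $\rho:\Gamma\to S_n$, then $\lambda_\new(Y/X)=\lambda_0(X,\mathrm{std}\circ\rho)$, where $\mathrm{std}$ is the standard representation of dimension $n-1$. If $Y$ is the Galois cover defined by a morphism $\rho$ to a finite group $G$, then $\lambda_\new(Y/X)$ is the minimum of $\lambda_0(X,\pi\circ\rho)$ over the non-trivial irreducible representations $\pi$ of $G$. The cover is connected if and only if $\lambda_\new(Y/X)>0$.

\subsection{Random flat bundles}\label{sec:bundles}

\subsubsection{Structure groups}

A \emph{structure group} is a product $G=K\times T$, where $K$ is a finite group or a compact connected semisimple Lie group, and $T$ is a torus. Either factor may be trivial. We say that $G$ is \emph{perfect} if it has no non-trivial representation of dimension $1$. Write $d_\lambda$ and $\chi_\lambda$ for the dimension and the character of an irreducible representation $\lambda\in\widehat K$, and set
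\[
\zeta(G)=\sum_{\lambda\in\widehat K}d_\lambda^{-2}.
\]
This value of the Witten zeta function is finite \cite{LL}, and it is at most $|K|$ for a finite group. It is bounded independently of $N$ for $K=\SU(N)$ \cite{GLM} and for $K=S_N$ \cite{LS}.

\subsubsection{The Yang--Mills measure of zero area}

Fix standard generators $a_1,b_1,\dots,a_g,b_g$ of $\Gamma$. When $K$ is finite, we give $\Hom(\Gamma,K)$ the uniform measure. When $K$ is semisimple, with heat kernel $p_t$, we give it the weak limit as $t\to0$ of the probability measures on $K^{2g}$ proportional to
\begin{equation}\label{eq:YM}
p_t([a_1,b_1]\cdots[a_g,b_g])\,da_1db_1\cdots da_gdb_g .
\end{equation}
This limit is the normalised Atiyah--Bott--Goldman measure \cite{Wit,Sen}.\footnote{Our proofs apply to any limit point of these measures.} The finite case is also of the form \eqref{eq:YM}, with $p_t=|K|\mathbf 1_{\{1\}}$.

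A \emph{random flat $G$-bundle} is a morphism $\rho:\Gamma\to G$ whose $K$-component has this law, and whose $T$-component is independent and Haar distributed on $\Hom(\Gamma,T)=T^{2g}$. Flat $\U(N)$-bundles are obtained from $G=\SU(N)\times\U(1)$.

The law of $\rho$ does not depend on the standard generators. Indeed, two positively oriented systems differ by an automorphism of the free group which preserves the conjugacy class of the relator, and such an automorphism preserves \eqref{eq:YM}.

\subsection{A question and the main results}

The analogy with \cite{BL,MOP} raises the following question.

\begin{question}\label{q}
Let $X$ have large genus and few short loops through each point. Do most double covers $Y$ of $X$ satisfy $\lambda_\new(Y/X)\ge\frac14-o(1)$? Given $\varepsilon>0$, is there an infinite tower of double covers in which every surface has $\lambda_1\ge\frac14-\varepsilon$?
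\end{question}

Some local assumption is needed. Suppose that $X$ contains a pair of pants whose three boundary geodesics are separating and very short. Every class of $H^1(X;\Z/2\Z)$ vanishes on this pair of pants, so every double cover has a new eigenvalue close to $0$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $X$ be a closed hyperbolic surface of genus $g$ and let $R\ge1$. Let $G$ be a structure group and $\pi$ a non-trivial irreducible unitary representation of $G$, of dimension $d$. Set $\Theta=g\,d\,\zeta(G)$ and
\begin{equation}\label{eq:Lambda}
\Lambda=\max\Big\{3,\ 2\log\log\Theta,\ \log M(X,R),\ \log\frac1{h(X)}\Big\},
\end{equation}
where the last entry may be omitted if $G$ is perfect. Then a random flat $G$-bundle $\rho$ satisfies
\[
\lambda_0(X,\pi\circ\rho)\ge\frac14-C\,\frac{\Lambda^4}{R^2}
\]
with probability at least $1-\Theta^{-2}$.
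\end{thm}

This answers the first part of Question \ref{q} for surfaces that expand mildly.

\begin{coro}\label{cor:covers}
Consider a sequence of surfaces $X$ of genus $g\to\infty$, and scales $R$, such that
\[
\frac{R}{(\log\log g)^2}\to\infty\quad\text{and}\quad M(X,R)+\frac1{h(X)}\le(\log g)^{O(1)}.
\]
With probability tending to $1$, a uniformly random double cover $Y$ of $X$ satisfies $\lambda_\new(Y/X)\ge\frac14-o(1)$. The same holds for uniformly random covers of degree $n\ge2$, and for uniformly random Galois covers with finite group $G$, whenever $n$ and $|G|$ are at most $g^{O(1)}$.
\end{coro}

Typical surfaces satisfy these assumptions.

\begin{thm}\label{thm:WP}
Let $X$ be a Weil--Petersson random surface of genus $g\to\infty$. Let $G$ and $\pi$ be as in Theorem \ref{thm:main}, possibly depending on $g$, with $\log\log\Theta=o(\sqrt{\log g})$. Then
\[
\lambda_0(X,\pi\circ\rho)\to\tfrac14\quad\text{in probability}.
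\]
In particular, for fixed $n\ge2$, a uniformly random cover $Y$ of $X$ of degree $n$ satisfies $\lambda_1(Y)\to\frac14$ in probability.
\end{thm}

Our last result answers the second part of Question \ref{q}.

\begin{thm}\label{thm:tower}
\begin{enumerate}
\item There are $c>0$ and closed hyperbolic surfaces $Y_j$, of genus $g_j\to\infty$, such that $\lambda_1(Y_j)\to\frac14$ and $\sys(Y_j)\ge c\log g_j$.
\item For every $\varepsilon>0$, there is an infinite tower $Y_0\leftarrow Y_1\leftarrow\cdots$ of connected double covers of closed hyperbolic surfaces such that
\[
\inf_j\lambda_1(Y_j)\ge\tfrac14-\varepsilon,\qquad \lambda_\new(Y_{j+1}/Y_j)\to\tfrac14,\qquad \sys(Y_j)\to\infty .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item For a fixed group and an expanding surface with systole greater than $R$, the error in Theorem \ref{thm:main} is $O((\log\log g)^4/R^2)$. This is the order obtained for graphs in \cite{MOP}. By \eqref{eq:upper}, the constant $\frac14$ cannot be improved.
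\item Congruence covers of compact arithmetic surfaces have logarithmic systole \cite{BS}, but the bound $\lambda_1\ge\frac14$ for them is Selberg's conjecture. We know of no earlier unconditional construction with both properties in point 1 of Theorem \ref{thm:tower}.
\item We do not obtain the bound $\frac14$ without an error term. We also do not know whether the Cheeger constant can be removed from \eqref{eq:Lambda} for groups that are not perfect.
\end{enumerate}
\end{rmk}

\subsubsection{Example and idea of proof for Theorem \ref{thm:main}}

Take $G=\Z/2\Z$ and let $\pi$ be the sign character. The expected Wilson loop $\E[\Tr\,\pi(\rho(\gamma))]$ is $1$ if $\gamma$ is null-homologous modulo $2$, and $0$ otherwise. The trace formula gives a geodesic of length $\ell$ a weight of about $e^{-\ell/2}$. To reach $\frac14$, we must show that only about $g\,e^{\ell/2}$ geodesics of length $\ell$ contribute, up to a length that is a large multiple of $\log g$.

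Cut $X$ along such a geodesic $\gamma$. As $\gamma$ is very short compared with the area of $X$, one of the pieces covers almost all of $X$. Suppose that this piece lies on both sides of some arc of $\gamma$. Then a closed curve crosses $\gamma$ exactly once, and the expectation vanishes. For a general group it nearly vanishes, by absolute continuity.

Otherwise, each arc of $\gamma$ borders the large piece at most once. The complement $W$ of this piece then has small area and boundary length at most $\ell$. The bound on $M(X,R)$ forces $W$ to be a thin ribbon graph. Each ribbon has two sides, so the graph has length about $\ell/2$ at most. There are about $g\,e^{\ell/2}$ such graphs, and each carries few geodesics.

\section{Partition functions and absolute continuity}\label{sec:PF}

\subsection{Character decomposition}

The formulas of this subsection are classical, and we use them as in \cite[Section 3.1]{DL}. We have $p_t=\sum_\lambda e^{-tc_\lambda/2}d_\lambda\chi_\lambda$, where $c_\lambda\ge0$, and $c_\lambda=0$ if $K$ is finite. By Schur orthogonality,
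\[
\int_{K^2}\chi_\lambda(x[a,b])\,da\,db=d_\lambda^{-2}\chi_\lambda(x).
\]
The partition function of a surface of genus $k$ with one boundary component is therefore
\begin{equation}\label{eq:Zkt}
Z_{k,t}(x)=\int_{K^{2k}}p_t\Big(x\prod_{i=1}^k[a_i,b_i]\Big)\prod_{i=1}^kda_i\,db_i=\sum_{\lambda\in\widehat K}e^{-tc_\lambda/2}d_\lambda^{1-2k}\chi_\lambda(x).
\end{equation}
Let $k\ge2$. Since $|\chi_\lambda|\le d_\lambda$, this series converges uniformly as $t\to0$ to
\[
Z_k(x)=\sum_{\lambda\in\widehat K}d_\lambda^{1-2k}\chi_\lambda(x).
\]
The function $Z_k$ is the density of a product of $k$ commutators of independent Haar variables. Separating the representations of dimension $1$ gives
\begin{equation}\label{eq:Zbound}
\Big|Z_k(x)-\sum_{d_\lambda=1}\chi_\lambda(x)\Big|\le\sum_{d_\lambda\ge2}d_\lambda^{2-2k}\le\varepsilon_k,\qquad\text{where }\varepsilon_k=4^{2-k}\zeta(G).
\end{equation}

\subsection{Holonomy in a subsurface}

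In this subsection, $B_1,\dots,B_s$ are disjoint compact subsurfaces of $X$, each of genus $k\ge2$ with one boundary component. We assume that either $s=1$, or $s=2$ and $G$ is perfect. The closure $X'$ of their complement is connected, and $\pi_1(X')$ is free. Evaluation on a free basis identifies $\Hom(\pi_1(X'),G)$ with a power of $G$. The resulting Haar measure does not depend on the basis.

\begin{prop}\label{prop:density}
If $\varepsilon_k\le1$, the restriction of $\rho$ to $\pi_1(X')$ has a density $f$ with respect to the Haar measure, and $|f-1|\le4\varepsilon_k$.
\end{prop}

\begin{proof}
By the classification of surfaces, we can choose standard generators such that $B_1$ carries the first $k$ handles and, if $s=2$, $B_2$ carries the next $k$. Let $y_j$ be the product of the commutators of the handles in $B_j$. Let $y$ be the product of the commutators of the remaining handles.

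Suppose that $s=1$. The remaining generators form a basis of $\pi_1(X')$. The $T$-component of $\rho$ is Haar distributed on them, so we only consider $K$. Integrate \eqref{eq:YM} over the first $k$ handles using \eqref{eq:Zkt}, and let $t\to0$. This gives
\[
f=\frac{Z_k(y)}{Z_g(1)}.
\]
Let $n_1\ge1$ be the number of one-dimensional representations of $K$. They all take the value $1$ at $y$, which is a product of commutators. By \eqref{eq:Zbound}, we have $|Z_k(y)-n_1|\le\varepsilon_k$ and $n_1\le Z_g(1)\le n_1+\varepsilon_k$. Hence $|f-1|\le2\varepsilon_k$.

Suppose that $s=2$, so that $G=K$ and $n_1=1$. The relation reads $y_1y_2y=1$, and a basis of $\pi_1(X')$ is formed by $y_1$ and the remaining generators. Under the Haar measure on $K^{2g}$, the variable $y_1$ has density $Z_k$. Integrating over the handles of $B_2$ and letting $t\to0$ gives
\[
f=\frac{Z_k(y_1)Z_k(yy_1)}{Z_g(1)}.
\]
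Each of the three terms is within $\varepsilon_k$ of $1$, and the denominator is at least $1$. Hence $|f-1|\le3\varepsilon_k+\varepsilon_k^2\le4\varepsilon_k$.
\end{proof}

\begin{coro}\label{cor:vanish}
Let $\gamma$ be a loop in $X'$ that meets a properly embedded arc of $X'$ exactly once, transversally. For every non-trivial irreducible representation $\pi$ of $G$, of dimension $d$,
\[
|\E[\Tr\,\pi(\rho(\gamma))]|\le4d\,\varepsilon_k .
\]
\end{coro}

\begin{proof}
We may assume that $\varepsilon_k\le1$. The arc $\alpha$ does not separate $X'$, because a loop crosses it exactly once. Thus $\pi_1(X')=\pi_1(X'\setminus\alpha)*\langle u\rangle$, and $\gamma$ is conjugate to $uw$ for some $w\in\pi_1(X'\setminus\alpha)$. Under the Haar measure on $\Hom(\pi_1(X'),G)$, the holonomy of $uw$ is Haar distributed in $G$, so its trace in $\pi$ has mean zero. The bound follows from Proposition \ref{prop:density}.
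\end{proof}

\section{Counting geodesics with no free edge}\label{sec:count}

This section is deterministic. We fix $X$, $R$ and $\Lambda$ such that
\begin{equation}\label{eq:standing}
\Lambda\ge3,\qquad M:=M(X,R)\le e^\Lambda,\qquad R\ge C_0\Lambda^2,
\end{equation}
where $C_0$ is a sufficiently large absolute constant. We set $\eta=\Lambda^2/R\le1/C_0$. The constants implied by $O(\cdot)$ are absolute and do not depend on $C_0$.

\subsection{Orbits and faces}

\begin{lem}\label{lem:orbits}
\begin{enumerate}
\item A disc of radius $R/2$ in $\Hyp$ contains at most $M$ points of any $\Gamma$-orbit. A disc of radius $t$ contains $O(Me^t)$ such points.
\item A ball of radius $t\in[1,R/2]$ in $X$ has area at least $e^t/M$. Moreover, $g\ge e^{R/3}$, and $X$ is covered by $O(gM)$ balls of radius $1$.
\item We have $\sys(X)\ge1/M$.
\item There are $O(gM^2e^\ell)$ oriented closed geodesics of length at most $\ell$, primitive or not.
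\end{enumerate}
\end{lem}

\begin{proof}
Two points in a disc of radius $R/2$ are at distance at most $R$, and a disc of radius $t$ is covered by $O(e^t)$ unit discs. This proves point 1.

By point 1, the projection to $X$ is at most $M$-to-one on a disc of radius $t\le R/2$. Such a disc has area $2\pi(\cosh t-1)$, which is at least $e^t$ if $t\ge1$. Taking $t=R/2$ gives $4\pi g\ge e^{R/2-\Lambda}$, whence $g\ge e^{R/3}$. Taking $t=\frac12$ shows that a maximal $1$-separated subset of $X$ has $O(gM)$ points. This proves point 2.

The powers of a shortest geodesic give $M\ge R/\sys(X)$, and point 3 follows. Finally, fix a lift of each centre of the balls of point 2. A closed geodesic of length at most $\ell$ is represented by an element of $\Gamma$ that moves one of these lifts by at most $\ell+2$. Point 4 then follows from point 1.
\end{proof}

Let $\gamma$ be a primitive closed geodesic of length $\ell$. Its image is a finite graph whose vertices are the self-intersection points. If $\gamma$ is simple, we regard it as a single edge. Each edge is traversed exactly once and has two sides. A \emph{face} is a connected component $F$ of $X\setminus\gamma$. Its perimeter $\per(F)$ is the total length of the sides that belong to it, so the perimeters add up to $2\ell$.

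\begin{dfn}
A face is \emph{large} if its genus is at least $e^{3\Lambda}$. An edge is \emph{free} if both of its sides belong to large faces.
\end{dfn}

The metric completion $\overline F$ of a face is a compact hyperbolic surface with piecewise geodesic boundary, and all its corners have angle less than $\pi$. If $\chi(F)<0$, it contains a convex core $F^\circ$, which is bounded by closed geodesics and has area $2\pi|\chi(F)|$. The rest of $\overline F$ consists of one collar for each boundary component.

In Fermi coordinates along $\partial F^\circ$, a collar has the form $0\le t\le u(s)$. Its area is $\int\sinh u\,ds$, and its outer boundary has length at least $\int\cosh u\,ds$. Therefore
\begin{equation}\label{eq:core}
|\partial F^\circ|\le\per(F)\quad\text{and}\quad\area(F)\le\area(F^\circ)+\per(F).
\end{equation}
If $F$ is an annulus, the same computation gives $\area(F)\le\per(F)$. This bound also holds for a disc, by the isoperimetric inequality.

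\begin{lem}\label{lem:unique}
If $\ell\le e^\Lambda$ and $h(X)\ge e^{-\Lambda}$, then $\gamma$ has at most one large face.
\end{lem}

\begin{proof}
A face with at most half of the total area has area at most $2\ell/h(X)\le2e^{2\Lambda}$. A large face has area at least $2\pi(2e^{3\Lambda}-1)$, so it covers more than half of $X$.
\end{proof}

\begin{lem}\label{lem:W}
Suppose that $\ell\le e^\Lambda$ and that $\gamma$ has no free edge. Then $\gamma$ lies in a compact connected subsurface $W\subset X$, with non-empty geodesic boundary, such that
\[
\area(W)\le e^{O(\Lambda)}\quad\text{and}\quad|\partial W|\le\ell .
\]
\end{lem}

\begin{proof}
The cores of the faces with $\chi<0$ have total boundary length at most $2\ell$. By Lemma \ref{lem:orbits}, they have at most $2\ell M$ boundary components altogether, so there are at most $2\ell M$ of them. Each one that is not large has genus less than $e^{3\Lambda}$. By \eqref{eq:core} and the bounds for discs and annuli, the complement of the cores of the large faces has area $e^{O(\Lambda)}$. Since $g\ge e^{R/3}$, there is at least one large face.

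Let $W$ be obtained from $X$ by removing the interiors of the cores of the large faces. If $\gamma$ is not simple, every boundary component of a face has a corner. A closed geodesic of $\overline F$ then cannot touch $\partial\overline F$, so the cores are disjoint and embedded in the open faces. If $\gamma$ is simple, its only edge is not free, so $\gamma$ separates $X$ and exactly one side is large. Then $W$ is the closure of the other side.

In both cases, $W$ is a subsurface with geodesic boundary. It is the union of $\gamma$ with faces and collars adjacent to $\gamma$, so it is connected. Each edge has at most one side in a large face. The perimeters of the large faces thus add up to at most $\ell$, and \eqref{eq:core} gives $|\partial W|\le\ell$.
\end{proof}

\subsection{A short spine}

\begin{prop}\label{prop:spine}
Suppose that $\ell\le e^\Lambda$ and that $\gamma$ has no free edge. There is a finite connected graph $\cS\subset X$ with geodesic edges such that:
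\begin{enumerate}
\item $\pi_1(\cS)$ has rank at least $2$ and injects into $\Gamma$;
\item $\gamma$ lies within distance $O(\Lambda)$ of $\cS$;
\item $\cS$ has $m=O(\ell\Lambda/R)$ edges;
\item the total length of $\cS$ satisfies $|\cS|\le\frac\ell2+O(\eta\ell)\le\frac{2\ell}3$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ be given by Lemma \ref{lem:W}. Let $\cS$ be the cut locus of $\partial W$, that is, the set of points of $W$ joined to $\partial W$ by at least two shortest segments. We use its standard description \cite{BE,Mon}. It is a finite connected graph with geodesic edges and with vertices of valence at least $3$, and $W$ retracts onto it along the shortest segments. Those issued from the vertices cut $W$ into $2m$ quadrilaterals, two for each edge. Each quadrilateral is bounded by an edge, two shortest segments and an arc of $\partial W$, and these arcs partition $\partial W$.

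We have $\chi(\cS)=\chi(W)<0$, and $W$ has geodesic boundary. This gives point 1. The number $v$ of vertices is at most $2|\chi(W)|\le e^{O(\Lambda)}$.

Let $D$ be the largest distance from a point of $W$ to $\partial W$. Then $W$ contains a ball of $X$ of radius $\min(D,R/2)$. By Lemma \ref{lem:orbits} and the bound on $\area(W)$, this radius is $O(\Lambda)$. It is thus less than $R/2$, and $D=O(\Lambda)$. Every point of $W$ is within distance $D$ of $\cS$, which gives point 2. The triangle inequality in each quadrilateral gives $2|\cS|\le|\partial W|+4mD$, so
\begin{equation}\label{eq:spine}
|\cS|\le\frac\ell2+2mD .
\end{equation}

To bound $m$, we use the argument of \cite{AHL}. Consider the non-backtracking random walk on the oriented edges of $\cS$, started from the uniform measure, which is stationary. Let $n=\lceil\log_2(vM)\rceil+2=O(\Lambda)$. The path formed by the first $n+1$ edges has mean length $(n+1)|\cS|/m$. By Markov's inequality, there is an initial edge from which this path has length at most
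\[
r=2(n+1)|\cS|/m
\]
with probability at least $\frac12$. Given the initial edge, each path has probability at most $2^{-n}$. There are therefore at least $2^{n-1}>vM$ such paths.

Lift them to $\Hyp$, starting from one lift of the initial edge. By point 1, they end at distinct lifts of vertices of $\cS$, all contained in a disc of radius $r$. Lemma \ref{lem:orbits} forces $r>R/2$. Together with \eqref{eq:spine}, this gives
\[
m\le\frac{4(n+1)}R\,|\cS|\le O(\Lambda/R)\,\ell+O(\eta)\,m .
\]
For $C_0$ large the last term can be absorbed, and point 3 follows. Substituting it in \eqref{eq:spine} proves point 4.
\end{proof}

\subsection{The counting estimate}

\begin{prop}\label{prop:count}
Let $R\le L\le e^\Lambda$ and $\ell\le L$. The number of oriented primitive closed geodesics with length at most $\ell$ and no free edge is at most $g\,e^{\ell/2+O(\eta L)}$.
\end{prop}

\begin{proof}
Since $\eta L\ge\Lambda^2$, factors $e^{O(\Lambda)}$ can be absorbed in $e^{O(\eta L)}$. We first encode the spine approximately, and then count the geodesics close to it.

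Fix a maximal $1$-separated subset $\mathcal N$ of $\Hyp$. A disc of radius $t$ contains $O(e^t)$ of its points. By Lemma \ref{lem:orbits}, there is $\mathcal N_0\subset\mathcal N$, with $O(gM)$ elements, such that every point of $X$ has a lift within distance $2$ of $\mathcal N_0$.

Let $\gamma$ be one of the geodesics to be counted, with spine $\cS$. Order and orient the edges $e_1,\dots,e_m$ so that each one starts either at the origin of $e_1$ or at the end of an earlier edge. Lift the origin of $e_1$ to a point $x_0$ within distance $2$ of some $z_0\in\mathcal N_0$. Then lift the edges in turn to segments $[x_{j(i)},x_i]$, with $j(i)<i$. For $1\le i\le m$, choose $z_i\in\mathcal N$ within distance $1$ of $x_i$, and put $n_i=\lceil|e_i|\rceil$. We call
\[
\big(m,\ z_0,\ (j(i),n_i,z_i)_{1\le i\le m}\big)
\]
the \emph{record} of $\gamma$.

There are $e^{O(\Lambda)}$ choices for $m$, and for each pair $(j(i),n_i)$. Given this pair and the previous points, there are $O(e^{n_i})$ choices for $z_i$. By Proposition \ref{prop:spine},
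\[
\sum_in_i\le|\cS|+m\le\frac\ell2+O(\eta L)\quad\text{and}\quad m\Lambda=O(\eta L).
\]
The number of records is therefore at most $g\,e^{\ell/2+O(\eta L)}$.

Now fix a record. Place points at spacing at most $1$ on each segment $[z_{j(i)},z_i]$, and project them to $X$. We obtain a set $P$ of $O(L)$ points which depends only on the record. By convexity of the distance, $[x_{j(i)},x_i]$ lies within distance $2$ of $[z_{j(i)},z_i]$. Every geodesic $\gamma$ with this record thus lies within distance $D'=O(\Lambda)$ of $P$.

Cut $\gamma$ into $q=\lceil4L/R\rceil$ arcs of length at most $R/4$. Join each cutting point to $P$ by a path of length at most $D'$. This shows that $\gamma$ is freely homotopic to a concatenation of $q$ geodesic arcs between points of $P$, each of length at most $R/4+2D'\le R/2$. By Lemma \ref{lem:orbits}, at most $M$ such arcs join two given points. The number of geodesics with the given record is therefore at most
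\[
(M\cdot\#P)^q\le e^{O(\Lambda L/R)}\le e^{O(\eta L)} .\qedhere
\]
\end{proof}

\section{Proof of the spectral gap estimates}\label{sec:proofs}

\subsection{The trace formula}

We apply the twisted Selberg trace formula, as in \cite{MNP}. Let $L\ge2$, and let $\varphi$ be the density of the sum of four independent uniform variables on $[-L/4,L/4]$. It is supported in $[-L,L]$ and bounded by $1$. Its Fourier transform
\[
\widehat\varphi(r)=\Big(\frac{\sin(rL/4)}{rL/4}\Big)^4
\]
is non-negative on $\R\cup i\R$. For $s>0$, the value $\widehat\varphi(is)$ increases with $s$, and
\begin{equation}\label{eq:phi}
\widehat\varphi(is)\ge\frac{e^{sL}}{(1+sL/2)^4},
\end{equation}
because $\sinh(x)/x\ge e^x/(1+2x)$ for $x>0$.

Let $\sigma:\Gamma\to\U(d)$ be a representation, and write the eigenvalues of the twisted Laplacian as $\frac14+r_j^2$, with $r_j\in\R\cup i\R$. The trace formula \cite{Hej} reads
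\begin{equation}\label{eq:trace}
\sum_j\widehat\varphi(r_j)=d(g-1)\int_\R r\tanh(\pi r)\widehat\varphi(r)\,dr+\sum_\gamma\frac{|\gamma_0|\,\varphi(|\gamma|)}{2\sinh(|\gamma|/2)}\,\Tr\,\sigma(\gamma).
\end{equation}
The sum runs over oriented closed geodesics $\gamma$, and $\gamma_0$ is the primitive geodesic of which $\gamma$ is a power. The first term on the right is $O(dg)$. The coefficient of $\Tr\,\sigma(\gamma)$ vanishes if $|\gamma|>L$, and otherwise it is at most $(1+L)e^{-|\gamma|/2}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is trivial for $R<C_0\Lambda^2$ once $C\ge C_0^2$. We may therefore assume \eqref{eq:standing}. Set
\[
L=\frac{3\log\Theta}\eta=\frac{3R\log\Theta}{\Lambda^2}.
\]
By Lemma \ref{lem:orbits}, we have $\log\Theta\ge\log g\ge R/3\ge\Lambda^2$. Hence
\[
R\le L\le\frac{9(\log\Theta)^2}{\Lambda^2}\le e^\Lambda .
\]
Take expectations in \eqref{eq:trace} with $\sigma=\pi\circ\rho$. We split the geodesics of length at most $L$ into three classes.

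\emph{Primitive geodesics with a free edge.} Let $k=\lceil e^{3\Lambda}\rceil$. Suppose first that both sides of the free edge lie in the same face $F$. Choose a compact subsurface $B_1\subset F$ of genus $k$ with one boundary component. Pick a point of the edge, and join one of its sides to $\partial B_1$ by a simple arc in $F\setminus B_1$. This arc connects two different boundary components of $\overline F\setminus\mathrm{int}\,B_1$, so it does not separate that surface. The other side can thus be joined to $\partial B_1$ by a disjoint arc. The union of the two arcs is properly embedded in $X'=X\setminus\mathrm{int}\,B_1$, and $\gamma$ crosses it exactly once.

Suppose next that the two sides lie in distinct large faces. By Lemma \ref{lem:unique}, this can only happen if the last entry of \eqref{eq:Lambda} was omitted, so $G$ is perfect. Choose subsurfaces $B_1$ and $B_2$ of genus $k$, one in each face. Join their boundaries by an arc that crosses $\gamma$ only once, on the free edge.

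In both cases, Corollary \ref{cor:vanish} gives $|\E[\Tr\,\sigma(\gamma)]|\le64\,d\,\zeta(G)\,4^{-k}$. By Lemma \ref{lem:orbits}, this class contributes at most
\[
\Theta\,e^{O(\Lambda)}e^L4^{-k}\le\Theta\,e^{O(\Lambda)},
\]
since $L\le k$.

\emph{Primitive geodesics with no free edge.} Group them according to the integer part of their length, and use $|\Tr\,\sigma(\gamma)|\le d$. By Proposition \ref{prop:count}, they contribute at most $dg\,e^{O(\eta L)}$.

\emph{Non-primitive geodesics.} Such a geodesic of length at most $\ell$ is determined by a primitive geodesic of length at most $\ell/2$ and an exponent at most $\ell M$. There are $O(gM^3Le^{\ell/2})$ of them for $\ell\le L$. Grouping by length again, they contribute at most $dg\,e^{O(\Lambda)}$.

Altogether,
\[
\E\Big[\sum_j\widehat\varphi(r_j)\Big]\le\Theta\,e^{O(\eta L)},
\]
and every term of the sum is non-negative. If $\lambda_0(X,\sigma)\le\frac14-s^2$ with $0<s\le\frac12$, the sum is at least $e^{sL-O(\Lambda)}$, by \eqref{eq:phi}. Markov's inequality yields an absolute constant $C_1$ such that
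\[
\PP\big(\lambda_0(X,\sigma)\le\tfrac14-s^2\big)\le\Theta\,e^{(C_1\eta-s)L}.
\]
This bound holds trivially for $s>\frac12$. For $s=(C_1+1)\eta$, its right-hand side is $\Theta e^{-\eta L}=\Theta^{-2}$, which proves the theorem.
\end{proof}

\subsection{Random covers and random surfaces}

\begin{proof}[Proof of Corollary \ref{cor:covers}]
For covers of degree $n$, apply Theorem \ref{thm:main} with $G=S_n$ and $\pi=\mathrm{std}$. As $\zeta(S_n)$ is bounded, we have $\Lambda=O(\log\log g)$.

For Galois covers with finite group $G$, apply the theorem to every non-trivial irreducible representation. The failure probabilities add up to at most $\sum_\pi(g\,d_\pi\,\zeta(G))^{-2}\le g^{-2}$. Therefore
\begin{equation}\label{eq:galois}
\PP\Big(\lambda_\new(Y/X)\ge\frac14-C\frac{\Lambda^4}{R^2}\Big)\ge1-g^{-2},
\end{equation}
where $\Lambda$ is given by \eqref{eq:Lambda} with $\Theta=g|G|^2$. Again $\Lambda=O(\log\log g)$.
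\end{proof}

We need the following known facts. There is $c_0>0$ such that, with probability tending to $1$ as $g\to\infty$, a Weil--Petersson random surface $X$ has these properties:
\begin{itemize}
\item[(a)] $h(X)\ge c_0$, $\sys(X)\ge1/\log g$, and $X$ contains an embedded disc of radius $c_0\log g$ \cite[Section 4]{Mir};
\item[(b)] $X$ is $R$-untangled for $R=\frac1{10}\log g$, as a consequence of the tangle-free property \cite{MT};
\item[(c)] $\lambda_1(X)\ge\frac14-o(1)$ \cite{AM}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:WP}]
Condition on a surface satisfying (a), (b) and (c), and take $R=\frac1{10}\log g$. By \eqref{eq:untangled}, we have $M(X,R)\le(\log g)^2$ for large $g$. Hence $\Lambda=O(\log\log\Theta)=o(\sqrt R)$. The lower bound on $\lambda_0$ follows from Theorem \ref{thm:main}, and the upper bound from \eqref{eq:upper}. For the last claim, use (c) and $\lambda_1(Y)=\min(\lambda_1(X),\lambda_\new(Y/X))$.
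\end{proof}

\subsection{Cyclic covers, systoles and towers}

A random cyclic cover of large degree keeps the spectral gap and removes short geodesics.

\begin{lem}\label{lem:cyclic}
There is an absolute constant $C_2$ with the following property. Let $n$ be the power of $2$ in $[g^{12},2g^{12})$, and let $\Lambda$ be given by \eqref{eq:Lambda}, last entry included, with $\Theta=gn^2$. If $R\ge C_2\Lambda^2$, then $X$ has a connected cyclic cover $Y$ of degree $n$, and of genus at most $g^{14}$, such that
\[
\lambda_\new(Y/X)\ge\frac14-C\frac{\Lambda^4}{R^2}\quad\text{and}\quad\sys(Y)\ge\min\Big(3R,\frac32\sys(X)\Big).
\]
If $X$ is $R$-untangled, then moreover $\sys(Y)\ge R/2$.
\end{lem}

\begin{proof}
Take $C_2\ge C_0$ so large that the bound on $\lambda_\new$ is positive. By Lemma \ref{lem:orbits}, the genus is then as large as we wish, and $3R\le9\log g\le e^\Lambda$. Let $\rho:\Gamma\to\Z/n\Z$ be uniformly random, and let $Y$ be the associated cover. By \eqref{eq:galois}, the spectral bound holds with probability at least $1-g^{-2}$. It implies that $Y$ is connected, of genus $n(g-1)+1\le g^{14}$.

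A closed geodesic of $Y$ with length at most $3R$ projects to a geodesic $\gamma_0^q$ of $X$, where $\gamma_0$ is primitive, $q\le3RM$ and $q\rho(\gamma_0)=0$. Suppose that $\gamma_0$ has a free edge. By Lemma \ref{lem:unique}, both sides of this edge lie in the same face, so some closed curve crosses $\gamma_0$ exactly once. The homology class of $\gamma_0$ is then primitive, and $\rho(\gamma_0)$ is uniform in $\Z/n\Z$. Hence $\PP(q\rho(\gamma_0)=0)\le q/n$.

By Lemma \ref{lem:orbits}, the probability that this happens for some such $\gamma_0^q$ is
\[
O\big(gM^3Re^{3R}/n\big)=O(g^{11}\log g/n).
\]
Here we used $e^{3R}\le g^9$ and $M^3\le e^{3\Lambda}\le g$. We can therefore choose $\rho$ so that the spectral bound holds, and so that every closed geodesic of $Y$ with length at most $3R$ lies over a primitive geodesic $\gamma_0$ with no free edge.

Let $\cS$ be the spine of such a $\gamma_0$. By Proposition \ref{prop:spine}, it contains a non-contractible cycle, so $\sys(X)\le|\cS|\le\frac23|\gamma_0|$. This proves the first bound on $\sys(Y)$. Next, a spanning tree of $\cS$ and two further edges give two loops with the same base point that generate a free group of rank $2$. Each has length at most $2|\cS|\le2|\gamma_0|$. If $X$ is $R$-untangled, it follows that $2|\gamma_0|>R$.
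\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
\emph{Point 1.} For each large $g$, choose a surface $X$ satisfying (a), (b) and (c). Apply Lemma \ref{lem:cyclic} with $R=\frac1{10}\log g$, so that $\Lambda=O(\log\log g)$. The cover $Y$ has genus at most $g^{14}$, systole at least $\frac1{20}\log g$, and $\lambda_1(Y)\ge\frac14-o(1)$. The matching upper bound is Huber's theorem \cite{Hub}.

\emph{Point 2.} We may assume that $\varepsilon\le\frac1{20}$. By Buser's inequality $\lambda_1\le2h+10h^2$ \cite{Bus}, a surface with $\lambda_1\ge\frac14-\varepsilon$ has $h\ge\frac1{20}$. Let $X_0$ be a surface given by point 1, of very large genus $g_0$, and put
\[
R_j=\frac12\Big(\frac32\Big)^j\sys(X_0).
\]
We construct inductively covers $X_j$, of genus $g_j$, such that
\[
\log g_j\le14^j\log g_0,\qquad\sys(X_j)\ge2R_j,\qquad\lambda_1(X_j)\ge\tfrac14-\varepsilon .
\]

Suppose that $X_j$ has these properties. Then $M(X_j,R_j)=1$, and the number $\Lambda_j$ of Lemma \ref{lem:cyclic} is $O(\log\log g_0+j)$. Consequently
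\[
\frac{\Lambda_j^2}{R_j}=O\Big(\Big(\frac23\Big)^j\,\frac{(\log\log g_0+j)^2}{\log g_0}\Big).
\]
This bound tends to $0$ as $j\to\infty$, and it is uniformly small in $j$ when $g_0$ is large. Lemma \ref{lem:cyclic} thus gives a cover $X_{j+1}$ of $X_j$ with
\[
\sys(X_{j+1})\ge3R_j=2R_{j+1}\quad\text{and}\quad\lambda_\new(X_{j+1}/X_j)\ge\frac14-C\frac{\Lambda_j^4}{R_j^2}\ge\frac14-\varepsilon .
\]
It has the three required properties.

Each cover $X_{j+1}\to X_j$ is cyclic, with degree a power of $2$, so it is a composition of connected double covers. The new eigenvalues of these double covers are among those of $X_{j+1}$ over $X_j$. Inserting them gives the tower $(Y_j)$. Its systoles tend to infinity, its new eigenvalues are at least $\frac14-o(1)$, and \eqref{eq:upper} gives the matching upper bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHL} N. Alon, S. Hoory and N. Linial. The Moore bound for irregular graphs. \emph{Graphs Combin.} 18 (2002).

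\bibitem{AM} N. Anantharaman and L. Monk. Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps, I and II. arXiv:2304.02678 and arXiv:2502.12268.

\bibitem{BL} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26 (2006).

\bibitem{BE} B. H. Bowditch and D. B. A. Epstein. Natural triangulations associated to a surface. \emph{Topology} 27 (1988).

\bibitem{Bus} P. Buser. A note on the isoperimetric constant. \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).

\bibitem{BS} P. Buser and P. Sarnak. On the period matrix of a Riemann surface of large genus. \emph{Invent. Math.} 117 (1994).

\bibitem{DL} A. Dahlqvist and T. Lemoine. Large $N$ limit of Yang--Mills partition function and Wilson loops on compact surfaces. arXiv:2201.05882.

\bibitem{GLM} R. Guralnick, M. Larsen and C. Manack. Low degree representations of simple Lie groups. \emph{Proc. Amer. Math. Soc.} 140 (2012).

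\bibitem{Hej} D. A. Hejhal. \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol. I}. Lecture Notes in Math. 548, Springer, 1976.

\bibitem{HMT} W. Hide, D. Macera and J. Thomas. Spectral gap with polynomial rate for random covering surfaces. Preprint, 2025.

\bibitem{HM} W. Hide and M. Magee. Near optimal spectral gaps for hyperbolic surfaces. \emph{Ann. of Math.} 198 (2023).

\bibitem{Hub} H. Huber. \"Uber den ersten Eigenwert des Laplace-Operators auf kompakten Riemannschen Fl\"achen. \emph{Comment. Math. Helv.} 49 (1974).

\bibitem{JMOPT} F. G. Jeronimo, T. Mittal, R. O'Donnell, P. Paredes and M. Tulsiani. Explicit abelian lifts and quantum LDPC codes. In \emph{ITCS 2022}.

\bibitem{LL} M. Larsen and A. Lubotzky. Representation growth of linear groups. \emph{J. Eur. Math. Soc.} 10 (2008).

\bibitem{LS} M. W. Liebeck and A. Shalev. Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks. \emph{J. Algebra} 276 (2004).

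\bibitem{LM} L. Louder and M. Magee. Strongly convergent unitary representations of limit groups. arXiv:2210.08953.

\bibitem{MNP} M. Magee, F. Naud and D. Puder. A random cover of a compact hyperbolic surface has relative spectral gap $\frac3{16}-\varepsilon$. \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{MPvH} M. Magee, D. Puder and R. van Handel. Strong convergence of uniformly random permutation representations of surface groups. arXiv:2504.08988.

\bibitem{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. \emph{Ann. of Math.} 182 (2015).

\bibitem{Mir} M. Mirzakhani. Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus. \emph{J. Differential Geom.} 94 (2013).

\bibitem{MOP} S. Mohanty, R. O'Donnell and P. Paredes. Explicit near-Ramanujan graphs of every degree. In \emph{STOC 2020}.

\bibitem{Mon} G. Mondello. Riemann surfaces with boundary and natural triangulations of the Teichm\"uller space. \emph{J. Eur. Math. Soc.} 13 (2011).

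\bibitem{MN} L. Monk and F. Naud. Spectral gaps on large hyperbolic surfaces. arXiv:2601.13988.

\bibitem{MT} L. Monk and J. Thomas. The tangle-free hypothesis on random hyperbolic surfaces. \emph{Int. Math. Res. Not.} (2022).

\bibitem{Pet} B. Petri. Bass notes of random hyperbolic surfaces of large genus. arXiv:2607.06331.

\bibitem{Sen} A. N. Sengupta. The volume measure for flat connections as limit of the Yang--Mills measure. \emph{J. Geom. Phys.} 47 (2003).

\bibitem{Wit} E. Witten. On quantum gauge theories in two dimensions. \emph{Comm. Math. Phys.} 141 (1991).

\bibitem{WX} Y. Wu and Y. Xue. Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$. \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem{Zar} M. Zargar. Random flat bundles and equidistribution. Preprint, 2022.

\end{thebibliography}
\end{document}
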